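\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ag}{\mathcal A_g}
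\newcommand{\anom}{\mathrm{anom}}

\title{Unlikely intersections in complete subvarieties of $\mathcal A_g$\\ and elliptic curves of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a complete Hodge generic subvariety of $\Ag$, of any dimension, defined over $\Qb$. Consider the points of $V$ that are isogenous to a product $E_1^{k_1}\times\dots\times E_r^{k_r}$ of powers of pairwise non-isogenous elliptic curves, where some odd integer occurs exactly once among the $k_i$. We prove that these points are not Zariski dense, as the Zilber--Pink conjecture predicts. The condition on the $k_i$ holds for almost all partitions of $g$, and for odd $g$ it holds whenever $r\le 2$. The result applies in particular to complete families of Jacobians.

The main step is a bound for the height of such a point that is polynomial in its degree. Its proof uses neither a degeneration nor G-functions. We show that the abelian variety contains an elliptic curve whose degree is sublinear in the height, and that completeness forbids this when the height is large.
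\end{abstract}

\section{Introduction}

\subsection{Motivation}

\subsubsection*{The Zilber--Pink conjecture in $\Ag$}

Let $\Ag$ be the moduli space of principally polarized abelian varieties of dimension $g$. An irreducible subvariety is \emph{Hodge generic} if no proper special subvariety contains it. For such subvarieties Pink \cite{Pink} made the following prediction.

\begin{conj}\label{conj}
Let $V\subset\Ag$ be Hodge generic. The union of the sets $V\cap Z$, where $Z$ runs over the special subvarieties with $\dim V+\dim Z<\dim\Ag$, is not Zariski dense in $V$.
\end{conj}

When $V$ is defined over $\Qb$ and the $Z$ have positive dimension, most of what is known concerns curves that meet the boundary of $\Ag$. This paper is about the opposite situation, in which $V$ is complete and has arbitrary dimension. Our special subvarieties parametrize products of elliptic curves up to isogeny.

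\begin{definition}
An abelian variety is \emph{completely decomposable of type} $(k_1,\dots,k_r)$ if it is geometrically isogenous to $E_1^{k_1}\times\dots\times E_r^{k_r}$, where the $E_i$ are pairwise non-isogenous elliptic curves and $k_i\ge1$. It is \emph{of unpaired type} if, in addition, some odd integer occurs exactly once among $k_1,\dots,k_r$.
\end{definition}

The isogeny may have any degree and need not respect the polarizations. The proportion of partitions of $g$ that are unpaired tends to $1$ as $g\to\infty$; see Section~\ref{sec:examples}.

\begin{theorem}\label{thm:zp}
Let $g\ge3$ and let $V\subset\Ag$ be a complete Hodge generic subvariety defined over $\Qb$. Then the points of $V(\C)$ of unpaired type are not Zariski dense in $V$.
\end{theorem}

\subsubsection*{Height bounds}

To prove such a statement by the strategy of Pila and Zannier \cite{PZ}, one needs large Galois orbits. By the estimates of Masser and W\"ustholz, these follow from a bound
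\[
h(s)\le c_1[K(s):\Q]^{c_2}
\]
for the exceptional points $s$. The usual source of such a bound is Andr\'e's G-functions method \cite{Andre}, as developed by Daw and Orr \cite{DO1,DO2} and by Papas \cite{Papas}. One fixes a point $s_0$ with a degenerate or otherwise special fibre, and studies the places at which $s$ is close to $s_0$. On a curve, $s_0$ is an ample divisor, so these places account for the height of $s$. On a complete base of higher dimension there is no degenerate fibre, and a point of large height need not be close to $s_0$ anywhere.

\begin{question}
Can one bound the heights of exceptional points in a complete family, over a base of any dimension?
\end{question}

\subsection{Our main results}\label{sec:main}

\textbf{Our setting.} Let $V$ be as in Theorem~\ref{thm:zp}, with $\dim V>0$. We fix a smooth, projective, geometrically irreducible variety $S$ over a number field $K$, and a principally polarized abelian scheme $\mathcal A\to S$ whose moduli map is generically finite with image $V$. For $s\in S(\Qb)$ we write $A_s$ for the fibre and put
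\[
d(s)=[K(s):\Q],\qquad h(s)=\max\{1,h_F(A_s)\},
\]
where $h_F$ is the stable Faltings height.

\begin{theorem}\label{thm:height}
There are a dense open subset $S^\circ\subset S$ and a constant $c$ such that
\[
h(s)\le c\,d(s)^{9g^2}
\]
for every $s\in S^\circ(\Qb)$ for which $A_s$ is of unpaired type.
\end{theorem}

The proof compares two estimates for the degrees of the elliptic curves in $A_s$. Degrees are taken with respect to the principal polarization. The first estimate concerns a single abelian variety.

\begin{theorem}\label{thm:small}
Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field of degree $d$, and put $h=\max\{1,h_F(A)\}$. Suppose that $A$ is of unpaired type and that none of its elliptic factors has complex multiplication. Then $A_{\Qb}$ contains an elliptic curve of degree at most
\[
c(g)\,\bigl(d\,(h+\log d)\bigr)^{1-\frac1{9g^2}} .
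\]
\end{theorem}

A bound with some exponent follows from the work of Masser and W\"ustholz. What we need is an exponent strictly smaller than $1$, because the second estimate is linear. It holds for all fibres with an elliptic factor.

\begin{theorem}\label{thm:linear}
In the setting above, there are a dense open subset $S^\circ\subset S$ and a constant $c$ with the following property. If $s\in S^\circ(\Qb)$ and $A_s$ contains an elliptic curve of degree $n$, then $h(s)\le c\,n$.
\end{theorem}

\begin{remark}
We do not prove Conjecture~\ref{conj} in full, even for complete $V$. For types that are not unpaired, such as $(1,\dots,1)$, our method gives the exponent $1$ in Theorem~\ref{thm:small}, and no height bound follows. Theorem~\ref{thm:zp} also says nothing about abelian varieties with a simple factor of dimension at least two.
\end{remark}

\subsection{Applications to the Torelli locus}

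Let $T_g\subset\Ag$ be the closure of the locus of Jacobians. For every $g\ge3$ it contains complete Hodge generic curves and surfaces over $\Qb$. If $g$ is odd, every type with $r\le2$ is unpaired. Theorem~\ref{thm:zp} therefore gives the following.

\begin{cor}\label{cor:torelli}
Let $g\ge3$ be odd and let $V\subset T_g$ be a complete Hodge generic subvariety over $\Qb$. The points of $V$ whose Jacobian is isogenous to $E^a\times E'^{\,g-a}$, for some elliptic curves $E,E'$ and some $0\le a\le g$, are not Zariski dense in $V$. If $V$ is a curve, they are finite in number.
\end{cor}

There is also a statement with no genericity assumption. To obtain it, apply Theorem~\ref{thm:zp} to the components of the Zariski closure of the points in question.

\begin{cor}
Let $g\ge3$ and let $V\subset\Ag$ be any complete subvariety over $\Qb$. The points of $V(\Qb)$ of unpaired type lie in finitely many proper special subvarieties of $\Ag$.
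\end{cor}

\subsection{A brief summary of related results}

Our starting point is the paper \cite{Papas}. There Papas shows, for odd $g$, that a Hodge generic curve in $T_g$ has finitely many non-simple fibres if it meets the zero-dimensional stratum of the Baily--Borel boundary. Daw and Orr \cite{DO2} prove the large Galois orbits conjecture of PEL type for curves in $\Ag$ under the same boundary condition.

For curves in two threefolds the boundary condition has recently been removed. OpenAI \cite{OAI} treats curves in $\mathcal A_2$, and Papas \cite{Papas3} treats curves in $Y(1)^3$. Both works use G-functions centred at a special interior point of the curve.

In higher dimension, the known results include the Andr\'e--Oort conjecture for $\Ag$ \cite{Tsi}, results on a fixed isogeny class \cite{Orr}, and a reduction of the Zilber--Pink conjecture to varieties over $\Qb$ \cite{Generic}. We know of no earlier result that covers arbitrary complete Hodge generic subvarieties over $\Qb$, with $g\ge3$, and products of varying elliptic curves without complex multiplication.

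Several of our ideas come from elsewhere. Playing an upper bound for a height against an isogeny estimate with a good exponent is the scheme of Bilu and Parent \cite{BP}. Deducing an index bound from the period theorem, as in Proposition~\ref{prop:index}, follows Masser and W\"ustholz \cite{MW93}, Gaudron and R\'emond \cite{GR1}, and Le Fourn \cite{LF}. The use of Ax--Schanuel to study the Hodge bundle on complete subvarieties of $\Ag$ is due to Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST}. The counting argument follows Habegger and Pila \cite{HP} and Daw and Ren \cite{DR}. The main new ingredient is the lattice inequality of Proposition~\ref{prop:lattice}, which turns the parity of a multiplicity into a power saving.

\subsection{Organization of the paper}

Section~\ref{sec:tools} states the results that we quote. Sections~\ref{sec:order}--\ref{sec:small} prove Theorem~\ref{thm:small} and make no reference to a family. We attach to $A$ an order $R$ in a product of matrix algebras, bound its index by transcendence theory, and bound the degrees of elliptic curves in terms of this index. Section~\ref{sec:families} proves Theorem~\ref{thm:linear}. In Section~\ref{sec:height} we combine the two estimates. Section~\ref{sec:applications} contains the proof of Theorem~\ref{thm:zp} and some examples.

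\part{Background material}

\section{Notation and tools}\label{sec:tools}

Let $(A,\Theta)$ be a principally polarized abelian variety and let $\varphi\colon E\to A$ be a homomorphism from an elliptic curve. We put $\deg_\Theta\varphi=\deg\varphi^*\Theta$. If $\varphi\ne0$, its image is an elliptic curve of degree at most $\deg_\Theta\varphi$.

\subsection{Heights and transcendence estimates}

The height $h_F$ is additive in products and bounded below in each dimension. Under an isogeny of degree $N$ it changes by at most $\frac12\log N$ \cite{Fal}. For an elliptic curve we have \cite{Silverman}
\begin{equation}\label{eq:jheight}
h_F(E)\le\tfrac1{12}h(j(E))+O(1),\qquad h(j(E))\ll\max\{1,h_F(E)\}.
\end{equation}

We need the period theorem with the exponents obtained by Gaudron and R\'emond.

\begin{theorem}[{\cite[Th\'eor\`eme 1.2]{GR1}}]\label{thm:period}
Let $(B,\mathcal L)$ be a polarized abelian variety of dimension $b$ over a number field $L\subset\C$ of degree $d$. Let $\omega$ be a period of $B$ that is not a period of any proper abelian subvariety, and let $\|\omega\|$ be its norm for the Riemann form of $\mathcal L$. Then
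\[
(\deg_{\mathcal L}B)^{1/b}\le c(b)\,d\,\|\omega\|^2\max\{1,h_F(B),\log(d\|\omega\|^2)\}.
\]
\end{theorem}

We also use two estimates whose exponents are unimportant.

\begin{theorem}[{\cite{MW94,MW95}; see also \cite{GR2}}]\label{thm:mw}
There are constants $c,\kappa$, depending only on $g$, with the following property. Let $A$ be principally polarized of dimension $g$ over a number field $L$ of degree $d$, with all its endomorphisms defined over $L$. Put $h=\max\{1,h_F(A)\}$. Then:
\begin{enumerate}
\item the discriminant of $\End(A)$ for the Rosati trace form is at most $c(dh)^\kappa$;
\item there is an isogeny of degree at most $c(dh)^\kappa$ to $A$ from a product of powers of pairwise non-isogenous simple abelian varieties over $L$.
\end{enumerate}
\end{theorem}

All endomorphisms of an abelian variety are defined over an extension whose degree is bounded in terms of $g$ \cite{Silverberg}.

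\subsection{Functional transcendence and counting}

Let $\mathfrak H_g\subset\Sym_g(\C)$ be Siegel space and let $u\colon\mathfrak H_g\to\Ag(\C)$ be the uniformization. Write $\langle V'\rangle$ for the smallest weakly special subvariety containing an irreducible subvariety $V'$. A positive-dimensional irreducible subvariety $V'\subset V$ is \emph{anomalous} if
\[
\dim\langle V'\rangle-\dim V'<\dim\Ag-\dim V .
\]
Let $V^{\anom}$ be the union of the anomalous subvarieties of $V_\C$.

\begin{lemma}\label{lem:as}
Let $V\subset\Ag$ be Hodge generic.
\begin{enumerate}
\item $V^{\anom}$ is a proper Zariski closed subset of $V_\C$.
\item Let $Z\subset\Sym_g(\C)$ be a closed algebraic set with $\dim Z+\dim V\le\dim\Ag$. If $\mathcal U$ is a positive-dimensional irreducible analytic component of $Z\cap u^{-1}(V)$, then $u(\mathcal U)\subset V^{\anom}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $V^{\anom}$ is closed by \cite[Theorem 7.2]{DR}, whose Ax--Schanuel hypothesis is proved in \cite{MPT}. Since $\mathrm{PGSp}_{2g}$ is simple, the only weakly special subvariety of positive dimension through a Hodge generic point is $\Ag$. Hence $V^{\anom}$ contains no Hodge generic point. This proves (1).

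For (2), let $V'$ be the Zariski closure of $u(\mathcal U)$. The Ax--Schanuel theorem \cite{MPT} gives
$\dim\langle V'\rangle\le\dim Z+\dim V'-\dim\mathcal U$.
Thus $\dim\langle V'\rangle-\dim V'<\dim Z$, and $V'$ is anomalous.
\end{proof}

\begin{theorem}[\cite{GMST}]\label{thm:gmst}
A complete Hodge generic subvariety of $\Ag$ has dimension at most $g-1$.
\end{theorem}

\begin{theorem}[{\cite[Corollary 7.2]{HP}}]\label{thm:count}
Let $Y\subset\R^a\times\R^b$ be definable in an o-minimal structure and let $\varepsilon>0$. There is a constant $c$ with the following property. Suppose that, for some $T\ge1$, the points of $Y$ whose first component is rational of height at most $T$ have more than $cT^\varepsilon$ distinct second components. Then $Y$ contains a continuous path whose first component is semialgebraic and whose second component is not constant.
\end{theorem}

\part{Elliptic curves of small degree}

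Throughout this part, $A$ is a principally polarized abelian variety over a number field $L\subset\C$ of degree $d$, with all endomorphisms defined over $L$. We put $h=\max\{1,h_F(A)\}$. We assume that $A$ is completely decomposable of type $(k_1,\dots,k_r)$ and has no factor with complex multiplication. Implied constants depend only on $g$.

\section{The order attached to $A$}\label{sec:order}

Put $\Lambda=H_1(A(\C),\Z)$. The isotypic decomposition of the Hodge structure $\Lambda_\Q$ is
\[
\Lambda_\Q=\bigoplus_{i=1}^rH_i,\qquad H_i=W_i\otimes U_i .
\]
Here $W_i$ is the rational homology of an elliptic curve and $U_i$ is a $\Q$-vector space of dimension $k_i$. The commutant of $\End(A)_\Q=\prod\End(U_i)$ is $\prod\End(W_i)\cong M_2(\Q)^r$. We consider the order
\[
R=\Bigl\{x\in\prod_i\End(W_i):x\Lambda\subset\Lambda\Bigr\}.
\]

A maximal order containing $R$ has the form $O=\prod O_i$ with $O_i=\End(T_i)$, where $T_i\subset W_i$ is an $R$-stable lattice. \emph{We choose $O\supset R$ so that the index $[O\Lambda:\Lambda]$ is minimal.} By Morita equivalence there are lattices $N_i\subset U_i$ with
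\begin{equation}\label{eq:morita}
O\Lambda=\bigoplus_iT_i\otimes N_i .
\end{equation}

For $I\subset\{1,\dots,r\}$ we put $O_I=\prod_{i\in I}O_i$ and $H_I=\bigoplus_{i\in I}H_i$. A subscript $I$ on a lattice denotes its projection to $O_I$ or to $H_I$. We set
\[
e(I)=\log[O_I:R_I],\qquad e(\emptyset)=0 .
\]

\begin{prop}\label{prop:index}
There is a constant $c_0\ge1$, depending only on $g$, such that
\[
e(I)\le2|I|\,X\quad\text{for all }I,\qquad\text{where }X=\log\bigl(c_0\,d\,(h+\log d)\bigr).
\]
\end{prop}

\begin{proof}
\textbf{Step 1: The elliptic curves.} The Galois group of $L$ commutes with $\End(A)$, so it acts on $\Lambda\otimes\Z_\ell$ through $R\otimes\Z_\ell$ for every prime $\ell$. Since $T_i$ is $R$-stable, it is therefore the homology of an elliptic curve $E_i$ over $L$, with Galois action given through $R$.

Put $N=[O:R]$. Then $N\,O\Lambda\subset\Lambda$. By \eqref{eq:morita} there is an isogeny $A\to\prod E_i^{k_i}$ of degree at most $N^{2g}$. Hence
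\begin{equation}\label{eq:hEi}
\max\{1,h_F(E_i)\}\ll h+\log N .
\end{equation}

\textbf{Step 2: An auxiliary abelian variety.} Let $I\ne\emptyset$. For $i\in I$ choose a basis $\omega_i,\omega_i'$ of $T_i$ whose period ratio $\tau_i$ lies in the standard fundamental domain. The map $x\mapsto(x\omega_i,x\omega_i')$ identifies $O_i$ with $H_1(E_i^2,\Z)$, and the Galois action becomes left multiplication. So the sublattice $R_I\subset O_I$ defines an abelian variety $B$ over $L$ and an isogeny
\[
B\longrightarrow\prod_{i\in I}E_i^2
\]
of degree $[O_I:R_I]\le N$. By \eqref{eq:hEi} we have $\max\{1,h_F(B)\}\ll h+\log N$.

The unit $1\in R_I$ is a period of $B$, with components $(\omega_i,\omega_i')$. The $E_i$ are pairwise non-isogenous and have no complex multiplication, and $\omega_i,\omega_i'$ are linearly independent over $\Q$. Hence $1$ is not a period of any proper abelian subvariety.

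\textbf{Step 3: The polarization.} Put $y_i=\Imag\tau_i$, $a_i=\lceil y_i\rceil$ and $a=\prod_{i\in I}a_i$, so that $y_i\le a_i\le2y_i$. Give the two factors of $E_i^2$ the polarizations of degrees $aa_i$ and $a/a_i$. Let $\mathcal L$ be the pullback of the product polarization to $B$. Since $|\tau_i|^2\le\frac43y_i^2$, we get
\[
\|1\|^2=a\sum_{i\in I}\Bigl(\frac{a_i}{y_i}+\frac{|\tau_i|^2}{a_iy_i}\Bigr)\le4ga,
\qquad \deg_{\mathcal L}B\ge a^{2|I|}[O_I:R_I].
\]
Moreover $y_i\ll1+d\,h(j(E_i))$. By \eqref{eq:jheight} and \eqref{eq:hEi}, this gives $\log a\ll h+\log d+\log N$. Theorem~\ref{thm:period} now yields
\begin{equation}\label{eq:indexraw}
[O_I:R_I]^{1/(2|I|)}\ll d\,(h+\log d+\log N).
\end{equation}
Taking $I=\{1,\dots,r\}$, we find $\log N\ll\log(2dh)$. Substituting this in \eqref{eq:indexraw} proves the proposition.
\end{proof}

\section{A lattice inequality}\label{sec:lattice}

We now bound indices such as $[O\Lambda:\Lambda]$ in terms of the numbers $e(I)$. The idea is to generate $O\Lambda$ over $O$ by as few elements of $\Lambda$ as possible.

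\subsection{General vectors}

Let $T$ and $N$ be vector spaces of dimensions $2$ and $k$ over an algebraically closed field, and let $\Omega\subset T\otimes N$ be a subspace. Each $\xi\in T^*$ defines a map $T\otimes N\to N$. The \emph{support} of $v\in T\otimes N$ is the subspace $[v]=\{\xi(v):\xi\in T^*\}$ of $N$. For $\xi\ne0$, let $c(\xi)$ be the codimension of $\xi(\Omega)$ in $N$.

We say that $\Omega$ \emph{spans} if the supports of its elements span $N$. In that case any two linearly independent forms $\xi,\eta$ satisfy
\begin{equation}\label{eq:span}
\xi(\Omega)+\eta(\Omega)=N,\qquad c(\xi)+c(\eta)\le k .
\end{equation}

\begin{lemma}\label{lem:general}
Suppose that $\Omega$ spans and that $c(\xi)\le k/2$ for all $\xi\ne0$. Put $m=\lfloor k/2\rfloor$ and fix $\xi_0\ne0$. For $(v_1,\dots,v_{m+1})$ in a dense open subset of $\Omega^{m+1}$, the space $[v_1]+\dots+[v_m]$ has dimension $2m$ and, if $k$ is odd, does not contain $\xi_0(v_{m+1})$.
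\end{lemma}

\begin{proof}
The conditions are open, so it suffices to find one tuple. We do this by induction on $k$, under the weaker assumption that $\Omega$ spans and
\begin{equation}\label{eq:weak}
c(\xi)\le\lceil k/2\rceil\ \text{ for all }\xi\ne0,\qquad c(\xi_0)\le m .
\end{equation}
The case $k=0$ is empty. If $k=1$, then $c(\xi_0)=0$, which is the assertion.

Let $k\ge2$. A linear space of tensors of rank at most one lies in $t\otimes N$ for some $t\in T$, or in $T\otimes n$ for some $n\in N$. For $\Omega$, the first possibility contradicts \eqref{eq:weak} and the second contradicts spanning. So a general $v\in\Omega$ has $\dim[v]=2$.

Call a line in $T^*$ \emph{extremal} if $c(\xi)=\lceil k/2\rceil$ on it. For odd $k$ there is at most one extremal line, by \eqref{eq:span}. Suppose that $k$ is even and that there are three. They have generators of the form $\xi$, $\eta$, $\xi+\eta$. Then $N=\xi(\Omega)\oplus\eta(\Omega)$, so $\xi+\eta$ is injective on $\Omega$ and $\dim\Omega=m$. Since $\Omega$ spans, any basis $v_1,\dots,v_m$ of $\Omega$ will do.

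We may thus assume that there are at most two extremal lines. For a given $\xi$ with $c(\xi)>0$, a general $v\in\Omega$ satisfies $[v]\not\subset\xi(\Omega)$, because $\Omega$ spans. Choose $v_1$ with $\dim[v_1]=2$ so that this holds for the extremal lines, and also for $\xi_0$ if $c(\xi_0)>0$. On passing to $N/[v_1]$, these codimensions drop and no codimension increases. So the image of $\Omega$ spans and satisfies \eqref{eq:weak} with $k-2$ in place of $k$. We conclude by induction.
\end{proof}

The next lemma is the reason for our choice of $O$. Fix a prime $p$, and let a bar denote the tensor product with $\overline\F_p$.

\begin{lemma}\label{lem:stable}
For each $i$, the image $\Omega_i$ of $\overline\Lambda$ in $\overline T_i\otimes\overline N_i$ satisfies the hypotheses of Lemma~\ref{lem:general}.
\end{lemma}

\begin{proof}
The space $\Omega_i$ spans, by \eqref{eq:morita}. Suppose that $c(\xi)>k_i/2$ for some $\xi$. By \eqref{eq:span} the line through $\xi$ is unique, so we may take $\xi$ to be defined over $\F_p$. For $x\in R$ we have $(\xi\circ x)(\Omega_i)\subset\xi(\Omega_i)\ne\overline N_i$. Hence $\xi\circ x$ is a multiple of $\xi$, again by \eqref{eq:span}. It follows that $T_i'=\ker(\xi\colon T_i\to\F_p)$ is $R$-stable.

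Choose a basis $t_1,t_2$ of $T_i$ such that $pt_1,t_2$ is a basis of $T_i'$. Let $N_i'\subset N_i$ be the inverse image of $\xi(\Omega_i)$. It contains $pN_i$ and has index $p^{c(\xi)}$ in $N_i$. The projection of $\Lambda$ to $H_i$ lies in
\[
t_1\otimes N_i'+t_2\otimes N_i\ \subset\ T_i'\otimes p^{-1}N_i' .
\]
The index of this projection in the right-hand lattice is equal to its index in $T_i\otimes N_i$ multiplied by
\[
p^{-k_i}\cdot p^{2(k_i-c(\xi))}=p^{k_i-2c(\xi)}<1 .
\]
So replacing $T_i$ by $T_i'$ decreases $[O\Lambda:\Lambda]$. This contradicts the choice of $O$.
\end{proof}

\subsection{The inequality}

For $I\subset\{1,\dots,r\}$ and $j\ge1$, put $I(j)=\{i\in I:k_i\ge j\}$.

\begin{prop}\label{prop:lattice}
Let $J\subset O_I$ be a subgroup of finite index. Then
\begin{equation}\label{eq:lattice}
\log[(O\Lambda)_I:J\Lambda]\le\sum_{j\ge1}\tfrac12\log[O_{I(j)}:J_{I(j)}].
\end{equation}
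Suppose in addition that $1\in J$, that $k=\max_{i\in I}k_i$ is odd, and that $I(k)$ has one element. Then the coefficient $\frac12$ of the term $j=k$ may be replaced by $\frac13$.
\end{prop}

\begin{proof}
It suffices to prove the inequality for the $p$-parts of the indices, for each prime $p$. We tensor all lattices with the ring $\mathfrak o$ of Witt vectors of $\overline\F_p$, which preserves lengths. We write $\col$ for the colength of a sublattice, and put $c_j=\col(J_{I(j)}\subset O_{I(j)})$.

\textbf{Step 1: A filtration.} Suppose that, for each $i\in I$ with $k_i$ odd, we are given finitely many \emph{forbidden lines} in $\overline T_i$. They will be specified in Step~2, in terms of $J$ alone. The maps $\overline\Lambda\to\Omega_i$ are surjective. By Lemmas~\ref{lem:general} and~\ref{lem:stable}, we can therefore choose $v_1,\dots,v_g\in\Lambda$ whose images are general in every $\Omega_i$ and for every form $\xi_0$ that cuts out a forbidden line.

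Let $N_i^{(j)}\subset N_i$ be the span of the coordinates of the $i$-th components of $v_1,\dots,v_j$, taken with respect to a basis of $T_i$. By Nakayama's lemma it is a direct summand of rank $\min(2j,k_i)$. Filter $(O\Lambda)_I$ by the submodules
\[
F_j=\bigoplus_{i\in I}T_i\otimes N_i^{(j)} .
\]
Put $P_j=\{i\in I:k_i=2j-1\}$. There is an isomorphism
\[
F_j/F_{j-1}\cong O_{I(2j)}\times\prod_{i\in P_j}T_i
\quad\text{under which}\quad
xv_j\mapsto\bigl(x_{I(2j)},\,(x_it_i)_{i\in P_j}\bigr)
\]
for all $x\in O_I$. Here $t_i\in T_i$ is a primitive vector whose reduction lies on no forbidden line.

Let $J^{(j)}\subset O_{P_j}$ be the kernel of the projection $J_{I(2j-1)}\to J_{I(2j)}$. Its colength is $c_{2j-1}-c_{2j}$. Write $t=(t_i)_{i\in P_j}$. The image of $Jv_j$ in $F_j/F_{j-1}$ has colength $c_{2j}+\col(J^{(j)}t)$, where $J^{(j)}t$ is viewed in $\prod_{i\in P_j}T_i$. Since $Jv_j\subset J\Lambda\cap F_j$, we obtain
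\begin{equation}\label{eq:graded}
\col(J\Lambda)\le\sum_{j\ge1}\bigl(c_{2j}+\col(J^{(j)}t)\bigr).
\end{equation}

\textbf{Step 2: The forbidden lines.} For each $j$, choose a tuple $t'=(t_i')_{i\in P_j}$ of primitive vectors for which $\col(J^{(j)}t')$ is maximal. Forbid the reduction of the line through each $t_i'$. Then $t_i,t_i'$ is a basis of $T_i$. So $x\mapsto(xt,xt')$ is an isomorphism from $O_{P_j}$ onto $(\prod_{i\in P_j}T_i)^2$, and it sends $J^{(j)}$ into $J^{(j)}t\times J^{(j)}t'$. Therefore
\[
2\col(J^{(j)}t)\le\col(J^{(j)}t)+\col(J^{(j)}t')\le c_{2j-1}-c_{2j}.
\]
Together with \eqref{eq:graded}, this proves \eqref{eq:lattice}.

\textbf{Step 3: The saving.} Under the additional hypotheses, write $k=2j-1$ and $I(k)=\{i\}$. Then $c_{2j}=0$, and $J^{(j)}=J_{\{i\}}$ contains the scalars $\mathfrak o$. The quotient $J_{\{i\}}/\mathfrak o$ has colength $c_k$ in the module $O_i/\mathfrak o$, which is free of rank three. So its smallest elementary divisor is $p^\alpha$ with $\alpha\le c_k/3$. Hence $J_{\{i\}}$ contains $p^\alpha x$ for some $x\in O_i$ that is not scalar modulo $p$.

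The reduction of $x$ has at most two eigenlines, and we forbid these as well. Then $t_i,xt_i$ is a basis of $T_i$. The lattice $J_{\{i\}}t_i$ contains $t_i$ and $p^\alpha xt_i$, so its colength is at most $\alpha\le c_k/3$. Inserting this in \eqref{eq:graded} gives the last assertion.
\end{proof}

\section{Proof of Theorem~\ref{thm:small}}\label{sec:small}

After an extension of the base field of bounded degree, we are in the setting of this part.

\textbf{Step 1: The polarization.} The polarization is a symplectic form on $\Lambda_\Q$. We denote dual lattices by $\#$, so that $\Lambda^\#=\Lambda$. The spaces $H_i$ are mutually orthogonal. Since $E_i$ has no complex multiplication, the form on $H_i$ is $\psi_i\otimes\beta_i$, where $\psi_i$ is the principal polarization of $T_i$ and $\beta_i$ is a positive definite symmetric form on $U_i$.

Let $M_i$ be the dual of $N_i$ for $\beta_i$. Then
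\[
(O\Lambda)^\#=\bigoplus_iT_i\otimes M_i\ \subset\ \Lambda\ \subset\ O\Lambda .
\]
Thus $\beta_i$ is integral on $M_i$, with determinant $D_i=[N_i:M_i]$. A vector $w\in M_i$ defines a homomorphism $\varphi\colon E_i\to A$ by $t\mapsto t\otimes w$, and $\deg_\Theta\varphi=\beta_i(w,w)$. Put
\[
\mu=\min_i\frac{\log D_i}{k_i}.
\]
By Minkowski's theorem, $A$ contains an elliptic curve of degree $\ll\exp\mu$. It remains to prove that $\mu\le(1-1/(9g^2))X$, with $X$ as in Proposition~\ref{prop:index}.

For any $I$, the dual of $\Lambda_I$ in $H_I$ is $\Lambda\cap H_I$. Hence the index of $(O\Lambda)_I^\#$ in $\Lambda\cap H_I$ equals $[(O\Lambda)_I:\Lambda_I]$. Its index in $(O\Lambda)_I$ is $\prod_{i\in I}D_i^2$. Writing $g_I=\sum_{i\in I}k_i$, we get
\begin{equation}\label{eq:dual}
2g_I\mu\le2\sum_{i\in I}\log D_i=\log[(O\Lambda)_I:\Lambda_I]+\log[(O\Lambda)_I:\Lambda\cap H_I].
\end{equation}

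\textbf{Step 2: Three index bounds.} Let $k$ be an odd integer that occurs exactly once among the $k_i$. From now on put
\[
G=\{1,\dots,r\},\qquad I=\{i:k_i\le k\},\qquad P=G\setminus I,\qquad\sigma=2|P|X-e(P).
\]
We apply Proposition~\ref{prop:lattice} three times. Each time we bound the right-hand side by Proposition~\ref{prop:index}, using $\sum_j|G(j)|=g$ and $\sum_j|I(j)|=g_I$.

First take $J=R\subset O$, so that $J\Lambda=\Lambda$. Since $G(k+1)=P$, we obtain
\begin{equation}\label{eq:one}
\log[O\Lambda:\Lambda]\le gX-\tfrac12\sigma .
\end{equation}

Next take $J=R_I\subset O_I$, so that $J\Lambda=\Lambda_I$. The additional hypotheses of Proposition~\ref{prop:lattice} hold by the choice of $k$. The term $j=k$ is then at most $\frac23X$ instead of $X$, and
\begin{equation}\label{eq:two}
\log[(O\Lambda)_I:\Lambda_I]\le\bigl(g_I-\tfrac13\bigr)X .
\end{equation}

Finally take $J=\ker(R\to R_P)\subset O_I$, so that $J\Lambda\subset\Lambda\cap H_I$. For $j\le k$, the lattice $J_{I(j)}$ is the kernel of $R_{I(j)\cup P}\to R_P$. Hence
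\[
\log[O_{I(j)}:J_{I(j)}]=e(I(j)\cup P)-e(P)\le2|I(j)|X+\sigma .
\]
For $j>k$ the set $I(j)$ is empty. Therefore
\begin{equation}\label{eq:three}
\log[(O\Lambda)_I:\Lambda\cap H_I]\le g_IX+\tfrac k2\sigma .
\end{equation}

\textbf{Step 3: Conclusion.} Apply \eqref{eq:dual} to $G$ and to $I$. With \eqref{eq:one}, \eqref{eq:two} and \eqref{eq:three}, this gives
\[
g\,(X-\mu)\ge\tfrac12\sigma,\qquad g_I\,(X-\mu)\ge\tfrac16X-\tfrac k4\sigma .
\]
Adding $k/2$ times the first inequality to the second eliminates $\sigma$:
\[
\bigl(g_I+\tfrac12kg\bigr)(X-\mu)\ge\tfrac16X .
\]
Since $g_I+\frac12kg\le\frac32g^2$ and $X\ge0$, we conclude that $X-\mu\ge X/(9g^2)$. \qed

\part{The height bound and applications to unlikely intersections}

We return to the family $\mathcal A\to S$ of Section~\ref{sec:main}. Implied constants may now depend on this family.

\section{Elliptic curves in complete families}\label{sec:families}

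Let $\overline{\mathfrak A}_g$ be a smooth toroidal compactification over $\Z$ of the moduli stack \cite[Theorem IV.5.7]{FC}. It is proper and carries a semi-abelian scheme. The statements of this section involve only the geometric fibres over $S$, or over some dense open subset. We may therefore replace $S$ by a generically finite cover when proving them.

By Chow's lemma for stacks and resolution of singularities of the generic fibre, we may assume that $S$ has a flat projective model $\mathcal S$ over $\mathcal O_K$ to which the map to $\overline{\mathfrak A}_g$ extends. Then $\mathcal A$ extends to a semi-abelian scheme over $\mathcal S$. We write $\E$ for its Hodge bundle, which has rank $g$, and give it the Hodge metric at the archimedean places.

\subsection{An upper bound for the height of the elliptic curve}

\begin{prop}\label{prop:upper}
Let $s\in S(\Qb)$ and let $\varphi\colon E\to A_s$ be a non-zero homomorphism from an elliptic curve. Then $h(j(E))\ll\deg_\Theta\varphi$.
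\end{prop}

\begin{proof}
Put $n=\deg_\Theta\varphi$. Choose a number field $L$ over which $s$, $E$ and $\varphi$ are defined, and over which $E$ and $A_s$ have split semistable reduction.

\emph{Archimedean places.} The finitely many complex manifolds obtained from $S$ through embeddings of $K$ are compact. So there is $\rho>0$ such that every non-zero period of every fibre has squared norm at least $\rho$. At an embedding of $L$, write $E=\C/(\Z+\tau\Z)$ with $\tau$ in the standard fundamental domain. The period $1$ maps to a non-zero period of $A_s$ of squared norm $n/\Imag\tau$. Thus $\Imag\tau\le n/\rho$, and
\[
\log^+|j(E)|\le2\pi\Imag\tau+O(1)\ll n .
\]

\emph{Finite places.} The pullback of the boundary of $\overline{\mathfrak A}_g$ to $\mathcal S$ has empty generic fibre. Its ideal therefore contains an integer $M\ge1$. Let $v$ be a place of $L$ with $w=-\ord_vj(E)>0$. Let $\Gamma$ be the character group of the toric part of the reduction of $A_s$. The principal polarization turns the monodromy pairing into a positive definite form $Q$ on $\Gamma$.

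By \cite[Theorem IV.5.7]{FC}, there is a surjection $\Z^g\to\Gamma$ such that the pullback of $Q$ is $\sum_\nu m_\nu B_\nu$. Here the $B_\nu$ are the generators of one of a fixed finite set of cones. The $m_\nu\ge0$ are the valuations of local equations of the branches of the boundary, so $\sum m_\nu\le\ord_vM$. Hence $\Gamma$ is generated by vectors $x$ with $Q(x,x)\ll\ord_vM$.

Let $y\in\Gamma$ be the image under $\varphi$ of a generator of the period lattice of the Tate curve $E$. Functoriality of the monodromy pairing gives
\[
Q(y,y)=nw,\qquad Q(y,\Gamma)\subset w\Z .
\]
One of our generators $x$ has $Q(y,x)\ne0$. Then
\[
w^2\le Q(y,x)^2\le nw\,Q(x,x),
\]
and so $w\ll n\ord_vM$. Summing over $v$ with the usual weights, we find that the finite places contribute $\ll n\log M$ to $h(j(E))$.
\end{proof}

\subsection{A lower bound for the height of the elliptic curve}

Let $\pi\colon\mathbb P(\E)\to S$ be the bundle of one-dimensional quotients of $\E$. The Hodge bundle is semipositive in the sense of Griffiths \cite{Gri}. So the quotient metric on $\mathcal O(1)$ has a semipositive curvature form $\theta$, which is positive on the fibres of $\pi$. In particular $\mathcal O(1)$ is nef.

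\begin{lemma}\label{lem:positive}
If an irreducible closed subvariety $Y\subset\mathbb P(\E)_\C$ dominates $S$, then $\mathcal O(1)^{\dim Y}\cdot Y>0$.
\end{lemma}

\begin{proof}
Otherwise $\theta^{\dim Y}$ vanishes identically on the smooth locus of $Y$. On the open set where $\theta|_Y$ has maximal rank, its kernel then defines a foliation by complex submanifolds of positive dimension. Choose a point of this open set lying over some $s\in S(\C)$ at which $S\to V$ is quasi-finite, and whose image in $V$ is not in $V^{\anom}$. Let $\Delta$ be a disc through this point in its leaf. The map $\pi|_\Delta$ is not constant, since $\theta$ is positive on the fibres. So $\Delta\to V$ lifts to a non-constant map $\tau\colon\Delta\to\mathfrak H_g$.

Over $\Delta$, the line bundle $\mathcal O(-1)\subset\E^\vee\cong H^{0,1}$ has curvature zero. By Griffiths' formula, this curvature is a sum of two non-positive terms. They are given by the second fundamental form and by the adjoint of the Kodaira--Spencer map, so both of these vanish on the line bundle. A parallel section of the line bundle is therefore flat for the Gauss--Manin connection. Its complex conjugate is a non-zero flat section of $H^{1,0}$.

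In coordinates, this means that there are constant vectors $a,b\in\C^g$, with $b\ne0$, such that $\tau(\Delta)$ lies in
\[
Z=\{\tau\in\Sym_g(\C):a+\tau b=0\}.
\]
This is an affine subspace of codimension $g$, and $\dim V\le g$ by Theorem~\ref{thm:gmst}. Lemma~\ref{lem:as} shows that the image of $s$ lies in $V^{\anom}$, contrary to our choice.
\end{proof}

\begin{prop}\label{prop:lower}
There is a dense open subset $S^\circ\subset S$ such that, for every $s\in S^\circ(\Qb)$ and every non-zero homomorphism $\varphi\colon E\to A_s$ from an elliptic curve,
\[
h(s)\ll\max\{1,h_F(E)\}+\log\deg_\Theta\varphi .
\]
\end{prop}

\begin{proof}
The nef line bundle $\mathcal O(1)$ is big, by Lemma~\ref{lem:positive}. By Nakamaye's theorem \cite[Theorem 10.3.5 and Lemma 10.3.6]{Laz}, each irreducible component $Y$ of its augmented base locus satisfies $\mathcal O(1)^{\dim Y}\cdot Y=0$. By Lemma~\ref{lem:positive} again, none of them dominates $S$. Let $S^\circ$ be the complement of their images.

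Over $S^\circ$, a height for $\mathcal O(1)$ is bounded below by a positive multiple of an ample height on $\mathbb P(\E)$, up to a constant. The function $s\mapsto h_F(A_s)$ is a height for $\det\E$. Hence
\begin{equation}\label{eq:bigheight}
h(\pi(x))\ll\max\{1,h_{\mathcal O(1)}(x)\}\qquad\text{for }x\in\pi^{-1}(S^\circ)(\Qb).
\end{equation}

Take for $x$ the surjection $\varphi^*\colon\E_s\to\omega_E$. Then $h_{\mathcal O(1)}(x)$ is the normalized Arakelov degree of $\omega_E$ with the quotient norms. At the finite places $\varphi$ extends to the semistable models, so $\varphi^*$ has norm at most $1$ for the N\'eron structure on $\omega_E$. At the archimedean places $\varphi$ multiplies lengths by $(\deg_\Theta\varphi)^{1/2}$, so $\varphi^*$ has norm $\ll(\deg_\Theta\varphi)^{1/2}$. It follows that
\[
h_{\mathcal O(1)}(x)\le h_F(E)+\tfrac12\log\deg_\Theta\varphi+O(1).
\]
Combining this with \eqref{eq:bigheight} proves the proposition.
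\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $E\subset A_s$ have degree $n$. Proposition~\ref{prop:upper} and \eqref{eq:jheight} give $\max\{1,h_F(E)\}\ll n$. Proposition~\ref{prop:lower} then gives $h(s)\ll n$.
\end{proof}

\section{The height bound}\label{sec:height}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Let $S^\circ$ be as in Proposition~\ref{prop:lower}, and let $s\in S^\circ(\Qb)$ be such that $A_s$ is of unpaired type. Write $d=d(s)$ and $h=h(s)$. We may assume that $h\ge\log d$.

\textbf{Case 1: No factor has complex multiplication.} Theorems~\ref{thm:small} and~\ref{thm:linear} give
\[
h\ll(dh)^{1-1/(9g^2)} .
\]
Hence $h\ll d^{9g^2}$.

\textbf{Case 2: Some factor has complex multiplication.} By Theorem~\ref{thm:mw} there is an isogeny $\prod E_i^{k_i}\to A_s$ of degree $N\ll(dh)^\kappa$, with the $E_i$ defined over a field of degree $\ll d$. Say that $\mathcal O=\End(E_1)$ is an imaginary quadratic order of discriminant $D$. Its class number is $\ll d$, so Siegel's theorem gives $|D|^{1/2}\ll d^2$.

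The pullback of the polarization is a product of polarizations on the $E_i^{k_i}$. So the period lattice of $E_1^{k_1}$ has covolume at most $N$, and it contains a vector $\omega\ne0$ with $\|\omega\|^2\ll N$. The lattice $\mathcal O\omega$ spans a complex line. It defines a non-zero homomorphism $\varphi$ from $E=\C/\mathcal O$ to $A_s$, with $\deg_\Theta\varphi\ll|D|^{1/2}N$.

The number $j(E)$ is an algebraic integer, and each of its conjugates satisfies $\log^+|j|\ll|D|^{1/2}$. Proposition~\ref{prop:lower} and \eqref{eq:jheight} now give $h\ll d^2+\log(dh)$. Hence $h\ll d^2$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Large Galois orbits}

Inserting Theorem~\ref{thm:height} into Theorem~\ref{thm:mw}(1), we obtain the following.

\begin{cor}\label{cor:lgo}
There are constants $c,\delta>0$, with $\delta$ depending only on $g$, such that
\[
d(s)\ge c\,|\disc\End(A_s)|^{\delta}
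\]
for every $s\in S^\circ(\Qb)$ for which $A_s$ is of unpaired type.
\end{cor}

\subsection{The Zilber--Pink statement}

\begin{proof}[Proof of Theorem~\ref{thm:zp}]
A Hodge generic point is simple, so we may assume that $\dim V>0$. Let $\Sigma\subset V(\C)$ be the set of points of unpaired type. The type $(1,\dots,1)$ is not unpaired, so each point of $\Sigma$ has $r\le g-1$. By Theorem~\ref{thm:gmst},
\begin{equation}\label{eq:dim}
g+\dim V\le2g-1\le\dim\Ag .
\end{equation}

\textbf{Step 1: Reductions.} A point $x\in\Sigma$ lies on a special subvariety $Z$ of dimension at most $r$. Both $V$ and $Z$ are defined over $\Qb$. If $x$ is not algebraic, it therefore lies on a positive-dimensional component of $V\cap Z$. This component is anomalous by \eqref{eq:dim}. So it suffices to treat the algebraic points of $\Sigma$.

Shrink $S^\circ$ so that $S^\circ\to V$ is quasi-finite. Choose a proper closed subset $V_0\subset V$ over $\Qb$ that contains the algebraic points of $V^{\anom}$ and the complement of the image of $S^\circ$. After enlarging $K$, we may assume that $S^\circ$ and $V_0$ are defined over $K$. We show that $\Sigma$ has only finitely many algebraic points outside $V_0$.

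\textbf{Step 2: A definable set.} For $\tau\in\Sym_g(\C)$ put
\[
F_\tau=\{(a,b)\in\C^g\oplus\C^g:a+\tau b=0\}.
\]
If $\tau\in\mathfrak H_g$, the endomorphisms of $\C^g/(\Z^g+\tau\Z^g)$ are the matrices in $M_{2g}(\Z)$ that preserve $F_\tau$. For a tuple $f\in M_{2g}(\C)^{4g^2}$, let $Z_f\subset\Sym_g(\C)$ be the algebraic set of those $\tau$ for which every member of $f$ preserves $F_\tau$. By upper semicontinuity of fibre dimension, the set
\[
\mathcal Z=\{(f,\tau):\tau\in Z_f,\ \dim_\tau Z_f\le g-1\}
\]
is locally closed in the Zariski topology.

Since $V$ is complete, there is a compact semialgebraic set $\mathfrak F\subset\mathfrak H_g$ with $V(\C)\subset u(\mathfrak F)$. The set
\[
Y=\{(f,\tau)\in\mathcal Z:f\text{ is real},\ \tau\in\mathfrak F,\ u(\tau)\in V\setminus V^{\anom}\}
\]
is definable in $\R_{\mathrm{an}}$.

We claim that $Y$ contains no path as in Theorem~\ref{thm:count}. The first component of such a path would lie in a complex algebraic set of dimension at most one. By the definition of $\mathcal Z$, its second component would then lie in an algebraic set $Z\subset\Sym_g(\C)$ of dimension at most $g$. Being non-constant, it would meet a positive-dimensional component of $Z\cap u^{-1}(V)$. By \eqref{eq:dim} and Lemma~\ref{lem:as}, this component maps into $V^{\anom}$. That is excluded by the definition of $Y$.

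\textbf{Step 3: Counting.} Let $x\in\Sigma\setminus V_0$ be algebraic, put $D=[K(x):K]$, and choose $s\in S^\circ(\Qb)$ above $x$. Then $d(s)\ll D$. By Corollary~\ref{cor:lgo}, the endomorphism ring of each conjugate of $x$ has discriminant $\ll D^{1/\delta}$. The Rosati form is integral and positive definite. So each of these rings has a basis whose squared Rosati norms are $\ll D^{1/\delta}$.

Lift each of the $D$ conjugates of $x$ to a point $\tau\in\mathfrak F$. On $\mathfrak F$ the Rosati norm is uniformly comparable with the Euclidean norm on matrices. The basis above, completed by zeros, is therefore an integral tuple $f$ of height $\ll D^{1/\delta}$. A point of $Z_f$ near $\tau$ is determined by $r$ Hodge structures of rank two, one for each isotypic factor. Hence $\dim_\tau Z_f\le r\le g-1$, and $(f,\tau)\in Y$.

We have found $D$ points of $Y$ with distinct second components. Theorem~\ref{thm:count} with $\varepsilon=\delta/2$, together with Step~2, gives $D\ll D^{1/2}$. Thus $d(s)$ is bounded, and so is $h(s)$ by Theorem~\ref{thm:height}. The Northcott property of the Faltings height leaves finitely many possibilities for $x$.
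\end{proof}

\subsection{Examples}\label{sec:examples}

\textbf{Complete subvarieties.} The boundary of the Baily--Borel compactification of $\Ag$ has codimension $g$. General complete intersections through a Hodge generic algebraic point therefore give varieties $V$ as in Theorem~\ref{thm:zp}, in every dimension up to $g-1$. For $g\ge3$ the closure of $T_g$ meets the boundary in codimension three. The same construction then gives curves and surfaces in $T_g$, to which Corollary~\ref{cor:torelli} applies when $g$ is odd.

\medskip\noindent
\textbf{Unpaired types.} For $g=3$ the unpaired types are $(3)$ and $(2,1)$. For $g=5$ they are $(5)$, $(4,1)$, $(3,2)$, $(3,1,1)$ and $(2,2,1)$.

In general, the partitions that are not unpaired have the generating function
\[
\prod_{n\ge1}(1-x^n)^{-1}\prod_{n\text{ odd}}(1-x^n+x^{2n}).
\]
Put $x=\exp(-t)$ with $t>0$ small. The first product is at most $\exp(\pi^2/(6t))$. Every factor of the second is at most $1$, and those with $1\le nt\le2$ show that it is at most $\exp(-c/t)$ for some $c>0$. Taking $t=\pi/\sqrt{6g}$, we see that for large $g$ at most $\exp(\pi\sqrt{2g/3}-c'\sqrt g)$ partitions of $g$ are not unpaired, with $c'>0$. By the Hardy--Ramanujan formula, their proportion tends to zero.

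\medskip\noindent
\textbf{The limit of the method.} Glue two non-isogenous elliptic curves without complex multiplication along an anti-symplectic isomorphism of their $n$-torsion. The result is a principally polarized surface of type $(1,1)$, and both of its elliptic curves have degree $n$. Here $[O:R]=n^4$, so Proposition~\ref{prop:index} gives only $n\ll d(h+\log d)$. To reach the remaining types by this route, one would need to improve the exponent of $h$ in that proposition.

\begin{thebibliography}{99}
\small
\bibitem{Andre} Y. Andr\'e, \emph{G-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.
\bibitem{Generic} V. Aslanyan et al., \emph{Generic Zilber--Pink for Shimura varieties}, arXiv:2612.22702.
\bibitem{BP} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. 173 (2011).
\bibitem{DO1} C. Daw and M. Orr, \emph{Unlikely intersections with $E\times\mathrm{CM}$ curves in $\mathcal A_2$}, arXiv:1902.10483.
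\bibitem{DO2} C. Daw and M. Orr, \emph{The large Galois orbits conjecture under multiplicative degeneration}, arXiv:2306.13463.
\bibitem{DR} C. Daw and J. Ren, \emph{Applications of the hyperbolic Ax--Schanuel conjecture}, Compos. Math. 154 (2018).
\bibitem{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem{GR1} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. 89 (2014).
\bibitem{GR2} \'E. Gaudron and G. R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. 163 (2014).
\bibitem{Gri} P. Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. IH\'ES 38 (1970).
\bibitem{GMST} S. Grushevsky, G. Mondello, R. Salvati Manni and J. Tsimerman, \emph{Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.
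\bibitem{HP} P. Habegger and J. Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem{LF} S. Le Fourn, \emph{Surjectivity of Galois representations associated with quadratic $\Q$-curves}, Math. Ann. 365 (2016).
\bibitem{MW93} D. Masser and G. W\"ustholz, \emph{Periods and minimal abelian subvarieties}, Ann. of Math. 137 (1993); \emph{Galois properties of division fields of elliptic curves}, Bull. London Math. Soc. 25 (1993).
\bibitem{MW94} D. Masser and G. W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. 215 (1994).
\bibitem{MW95} D. Masser and G. W\"ustholz, \emph{Factorization estimates for abelian varieties}, Publ. Math. IH\'ES 81 (1995).
\bibitem{MPT} N. Mok, J. Pila and J. Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019).
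\bibitem{OAI} OpenAI, \emph{The $E\times\mathrm{CM}$ component of Zilber--Pink for curves in $\mathcal A_2$}; \emph{Quaternionic division points on curves in the Siegel threefold}; \emph{Elliptic squares and Zilber--Pink for curves in $\mathcal A_2$}, preprints, September 2026, github.com/openai/math.
\bibitem{Orr} M. Orr, \emph{Families of abelian varieties with many isogenous fibres}, arXiv:1209.3653.
\bibitem{Papas} G. Papas, \emph{Unlikely intersections in the Torelli locus and the G-functions method}, arXiv:2201.11240.
\bibitem{Papas3} G. Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.
\bibitem{PZ} J. Pila and U. Zannier, \emph{Rational points in periodic analytic sets and the Manin--Mumford conjecture}, Rend. Lincei Mat. Appl. 19 (2008).
\bibitem{Pink} R. Pink, \emph{A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, preprint, 2005.
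\bibitem{Silverberg} A. Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992).
\bibitem{Silverman} J. Silverman, \emph{Heights and elliptic curves}, in: Arithmetic geometry, Springer, 1986.
\bibitem{Tsi} J. Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal A_g$}, Ann. of Math. 187 (2018).
\end{thebibliography}

\end{document}
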